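# The surface law for charge fluctuations in three-dimensional Coulomb systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The variance of the charge in a large ball of an equilibrium Coulomb system is expected to grow like the surface area of the ball. We prove this in three dimensions, with periodic boundary conditions, for classical jellium, quantum jellium, and quantum matter made of electrons and nuclei. The upper bound holds at every density and temperature, including zero temperature, with no assumption on the decay of correlations. Lower bounds show that its order is optimal. The main step is a bound, uniform in the volume, on the variance of the electric potential. We obtain it by inserting and removing particles, in a way that resembles the energy-defect argument of Biskup and Crawford.

## 1. Introduction

### 1.1 Models and results

Let $\Lambda=(\mathbb R/L\mathbb Z)^3$ and $V=L^3$. For $k\in(2\pi/L)\mathbb Z^3$ put $\hat f(k)=\int_\Lambda f(x)e^{-ik\cdot x}dx$. The periodic Coulomb potential $g$ is defined by $\hat g(k)=4\pi/|k|^2$ and $\hat g(0)=0$. Any net charge is thus compensated by a uniform background.

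There are finitely many species $\alpha$, each with charge $e_\alpha$, mass $m_\alpha$ and finitely many spin states. The particle numbers are $N=(N_\alpha)$. Set
$$U=\sum_{i<j}e_ie_j\,g(x_i-x_j),\qquad T=-\sum_j\frac{\Delta_j}{2m_j},\qquad H=T+U .$$
We treat three models.

* **(CJ) Classical jellium:** one species of charge $1$, with law proportional to $e^{-\beta U}$.
* **(QJ) Quantum jellium:** one species of charge $1$, either fermions (the electron gas) or bosons.
* **(QM) Quantum matter:** electrons, which are fermions of charge $-1$, and one or more species of positively charged point nuclei of either statistics.

We write $\langle\cdot\rangle$ for the canonical Gibbs state. For $\beta=\infty$ it denotes any translation-invariant state supported on the ground states, or on the minimizers of $U$ in (CJ).

Fix arbitrary $\beta_0,\rho_0,\rho_1>0$ and assume
$$\beta_0\le\beta\le\infty,\qquad \rho_0\le N_\alpha/V\le\rho_1\quad\text{for all }\alpha. \tag{1}$$
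The positive constants $c,C,L_0$ depend only on $\beta_0,\rho_0,\rho_1$ and the species, unless stated otherwise. We always take $L\ge L_0$.

Let $Q(f)=\sum_je_jf(x_j)$, and let $Q(B_R)$ be the charge in the ball of radius $R$ about the origin. The electric potential and the charge structure factor are
$$\phi(x)=\sum_je_j\,g(x-x_j),\qquad S(k)=\frac1V\Big\langle\Big|\sum_je_je^{-ik\cdot x_j}\Big|^2\Big\rangle .$$

**Theorem 1.** *In all three models,*
$$\langle\phi(0)^2\rangle=\frac{16\pi^2}{V}\sum_{k\ne0}\frac{S(k)}{|k|^4}\le C, \tag{2}$$
*and*
$$\operatorname{Var}Q(B_R)\le CR^2\qquad\text{for all }0<R\le L/2. \tag{3}$$

**Theorem 2.** *Let $4\le R\le L/4$.*

*(a) In all three models, $\operatorname{Var}Q(B_R)+\operatorname{Var}Q(B_{2R})\ge cR^2$.*

*(b) In (QJ), $\operatorname{Var}Q(B_R)\ge cR^2$. In (CJ) with $\beta<\infty$, $\operatorname{Var}Q(B_R)\ge cR^2/\beta$.*

The laws of the particle positions are tight as $L\to\infty$. Every limit is stationary and satisfies (3) for all $R$, by Fatou's lemma. In particular, classical and quantum jellium are hyperuniform with the optimal rate.

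### 1.2 Previous results and what is new

Martin and Yalcin [18] and Lebowitz [15] derived the surface law under clustering assumptions. See [17] for a review and [9, §6] for the expectation that it holds generally. Debye screening has been proved for weakly coupled classical systems [4, 11]. The sine-Gordon correlation inequalities of [8] require charge symmetry and do not cover the models above.

At arbitrary temperature, the known results concern classical one-component gases.

* Chatterjee [5] proved the surface law up to a logarithm for a hierarchical model.
* Leblé [14] proved hyperuniformity in two dimensions.
* Serfaty [23] proved an $O(R^2)$ variance bound for *smooth* statistics at scale $R$ in three dimensions. Cohen and Hernández [6] gave a short proof for macroscopic smooth statistics on the torus, by bounding the potential.
* The best bound for balls in three dimensions is $O(R^2\log R)$, due to Lachièze-Rey [13]. It applies to the confined gas after averaging over the centre of the ball, and to its stationary limits. As noted there, that method cannot remove the logarithm without a better exponent for smooth statistics.

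For (CJ), Theorem 1 gives the sharp order, with no logarithm, at all scales. For (QJ) and (QM), I know of no earlier unconditional proof even of $\operatorname{Var}Q(B_R)=o(R^3)$. The interaction is essential there: the free Fermi gas has variance of order $R^3$ at positive temperature and $R^2\log R$ at zero temperature.

Our states are periodic, and their translation invariance plays the role of the averaging in [13]. We make no claim about confined systems, or about convergence of $R^{-2}\operatorname{Var}Q(B_R)$.

### 1.3 Method

Biskup and Crawford [3] rule out magnetization in spin systems with long-range antialigning forces. They rotate the spins by a position-dependent angle that is constant on an inner box. Adding the energy changes of the two opposite rotations cancels the first-order term and leaves only a Dirichlet energy of the angle. A nonzero magnetization would produce a long-range energy gain exceeding this cost, which a Gibbs state cannot allow.

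Our argument resembles theirs, with charge in the role of magnetization and the Coulomb force as the antialigning force. We use the gauge symmetry, and the angle is $g$ itself, flattened near the origin. This angle has bounded Dirichlet energy in three dimensions, and the generator of the rotation is essentially $\phi(0)$.

Consequently, weighting a quantum state by a Lipschitz function of the potential costs bounded energy. If the potential were often large, we could select those configurations and gain energy by inserting or removing one particle in the flat region. In the classical model the selection is free. Theorem 2(b) uses the two-sided deformation again, with translations in place of gauge rotations.

### 1.4 Conventions

Write $t_\pm=\max(\pm t,0)$, and $\|X\|=\langle X^2\rangle^{1/2}$ for real functions $X$ of the positions. Translation invariance gives
$$\operatorname{Var}Q(f)=\frac1V\sum_{k\neq0}|\hat f(k)|^2S(k). \tag{4}$$
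By scaling, $|\nabla^rg(x)|\le C_r|x|^{-1-r}$ on $[-L/2,L/2]^3$. On this cube $g-|x|^{-1}$ and its derivatives are bounded uniformly in $L$.

Fix a real radial $\chi\in C_c^\infty(B_1)$ with $\int\chi^2=1$, and put $\eta=\chi^2$. Fix $\kappa\in C_c^\infty(B_3)$ with $0\le\kappa\le1$ and $\kappa=1$ on $B_2$. Let $n$ be the number of particles in $B_2$. For a probability density $\xi$ on $\mathbb R^3$, write $\phi_\xi=\xi*\phi$.

Since $\rho_0,\rho_1$ are arbitrary, every estimate proved under (1) also applies to the particle numbers $N\pm1_\alpha$, in which one particle of species $\alpha$ is added or removed.

## 2. Energy bounds

Let $Y$ be the periodization of $e^{-|x|}/|x|$, and put $U_Y=\sum_{i<j}e_ie_jY(x_i-x_j)$. In (CJ) we set $T=0$.

**Lemma 3.**

*(i) We have $\langle T\rangle\le CV$, $\langle U\rangle\ge-CV$ and*
$$\frac1V\sum_{k\ne0}\frac{S(k)}{(1+|k|^2)^2}\le C. \tag{5}$$
*In jellium, also $\langle U_Y\rangle\le CV$.*

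*(ii) If $|\hat f(k)|\le(1+|k|^2)^{-1}$ for all $k$, then $\|Q(f)\|\le C$.*

*(iii) We have $\langle n^{5/3}\rangle\le C$. In jellium, $\|n\|\le C$.*

*Proof.* (i) Write $g=Y+w-4\pi/V$, where $\hat w(0)=0$ and $\hat w(k)=4\pi/(|k|^2(1+|k|^2))$ otherwise. Since $w(0)\le C$,
$$U=U_Y+D+O(V),\qquad D=\tfrac12\sum_{i,j}e_ie_jw(x_i-x_j)\ge0,\qquad \langle D\rangle=\tfrac12\sum_{k\ne0}\hat w(k)S(k). \tag{6}$$
We first show that
$$H\ge\tfrac12T+D-CV. \tag{7}$$
In jellium this follows from $U_Y\ge0$.

In (QM), let $\delta_i$ be the distance from electron $i$ to the nearest nucleus. Baxter's inequality ([1], [16, Theorem 5.4]) states that, in $\mathbb R^3$ with nuclear charges at most $Z$,
$$\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}\ge-(2Z+1)\sum_{\rm electrons}\delta_i^{-1}.$$
(Unequal charges reduce to equal ones because the left side is affine in each nuclear charge.)

We average this inequality over partitions, in the spirit of [10]. Take an isotropic Poisson process of planes, normalized so that $x$ and $y$ lie in the same cell with probability $e^{-|x-y|}$. Apply the inequality in each cell. Restricting to a cell can only increase $\delta_i$, so the same bound holds for the kernel $e^{-|x|}/|x|$.

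Apply that bound to $r^3$ adjacent copies of a configuration on $\Lambda$, divide by $r^3$, and let $r\to\infty$. Interactions of particles with their own images contribute $O(V)$. Hence $U_Y\ge-C\sum_i\delta_i^{-1}-CV$.

Now freeze the nuclei. For a normalized electronic state with density $\varrho$, the Lieb–Thirring inequality on the torus reads $\int\varrho^{5/3}\le C(\langle T_{\rm el}\rangle+N_{\rm el})$. It follows from the Euclidean inequality [16, Chapter 4] by a partition of unity. Also $\int_{\{\delta<1\}}\delta(x)^{-5/2}dx\le CV$, since each nucleus contributes a bounded amount. Young's inequality therefore gives, for every $\varepsilon>0$,
$$\sum_i\delta_i^{-1}\le\varepsilon T+C_\varepsilon V. \tag{8}$$
This proves (7).

Next we show $\langle H\rangle\le CV$. In (CJ), $\langle U\rangle$ decreases in $\beta$ and vanishes at $\beta=0$.

In the quantum models, put all bosons in a constant orbital and the fermions in the lowest plane waves. The direct terms vanish and the exchange terms are nonpositive, so $\inf\operatorname{spec}H\le CV$. Thus $\log\operatorname{Tr}e^{-\beta_0H}\ge-CV$. By (7) and comparison with ideal gases of fugacity $1/2$, we have $\log\operatorname{Tr}e^{-\beta_0H/2}\le CV$. Convexity of $\log\operatorname{Tr}e^{-\beta H}$ now gives $\langle H\rangle_\beta\le\langle H\rangle_{\beta_0}\le CV$.

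Together with (6) and (7), this proves (i).

(ii) The mean of $Q(f)$ is bounded. Its variance is bounded by (4) and (5).

(iii) In jellium, $n\le Q(\kappa)$, so (ii) applies. In (QM), let $n_{\rm el}$ count the electrons in a fixed cube containing $B_3$. Decompose configuration space according to which electrons lie in the cube. Antisymmetry and the Neumann eigenvalues of the cube show that the kinetic energy inside it is at least $c\langle n_{\rm el}^{5/3}\rangle-C$. By translation invariance that energy is at most $C\langle T\rangle/V$. Finally, $n\le C(n_{\rm el}+|Q(\kappa)|)$. ∎

## 3. The energy defect and the Gibbs property

For a real Lipschitz function $f$ of the positions, let
$$\Gamma(f)=\sum_j\frac{|\nabla_jf|^2}{2m_j}.$$
In (CJ) set $\Gamma=0$. In the quantum models, two opposite twists satisfy the quadratic form identity
$$e^{if}He^{-if}+e^{-if}He^{if}-2H=2\Gamma(f). \tag{9}$$
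This is the analogue of the energy-defect bound in [3].

Suppose $H\psi=E\psi$. Replace $f$ by $sf$ in (9), evaluate in $\psi$, divide by $2s^2$, and let $s\to0$. Since $(H-E)\psi=0$ and $(e^{isf}-1)\psi/s\to if\psi$ in $H^1$, we obtain the familiar localization formula
$$\big(f\psi,(H-E)f\psi\big)=\big(\psi,\Gamma(f)\psi\big). \tag{10}$$
Both identities hold on the unsymmetrized tensor product, so $f$ need not be symmetric.

Our angle and its generator are
$$\theta=(1-\kappa)g,\qquad \Phi=Q(\theta).$$
The angle vanishes on $B_2$, and $\int_\Lambda|\nabla\theta|^2\le C$. The Fourier coefficients of $\kappa g$ and of $g-\eta*g$ are $O((1+|k|^2)^{-1})$. Translation invariance and Lemma 3(ii) therefore give
$$\langle\Gamma(\Phi)\rangle\le C,\qquad \|\phi(0)-\Phi\|\le C,\qquad\|\phi(0)-\phi_\eta(0)\|\le C. \tag{11}$$

Let $\mathcal F(N)=-\beta^{-1}\log\operatorname{Tr}e^{-\beta H}$. In (CJ) the trace is replaced by $\frac1{N!}\int e^{-\beta U}$. At $\beta=\infty$, $\mathcal F$ is the minimal energy. Define the chemical potentials
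$$\mu_\alpha(N)=\mathcal F(N)-\mathcal F(N-1_\alpha).$$

Primes will refer to a second system with other particle numbers and the same $L,\beta$. At $\beta=\infty$, fix any admissible state for each choice of particle numbers.

In the quantum models, choose an eigenbasis $\psi_a$ of $H$ that diagonalizes the state, with energies $E_a$ and weights $p_a$. For a bounded operator $A$ from the unprimed to the primed space, put $A_{ba}=(\psi_b',A\psi_a)$ and
$$\mathcal E(A)=\sum_ap_a\big(A\psi_a,(H'-E_a)A\psi_a\big)=\sum_{a,b}p_a(E_b'-E_a)|A_{ba}|^2 .$$
The next lemma limits the energy that $A$ can gain. It is a form of the energy–entropy balance inequality [7].

**Lemma 4.** *For $t\ge0$,*
$$(\mathcal F'-\mathcal F)\langle A^*A\rangle\le\mathcal E(A)+t\langle A^*A\rangle+\beta_0^{-1}e^{-\beta_0t}\langle AA^*\rangle' .$$

*Proof.* Let $y=E_b'-E_a+t-(\mathcal F'-\mathcal F)$. For finite $\beta$,
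$$-p_ay\le\beta^{-1}p_ae^{-\beta y}=\beta^{-1}e^{-\beta t}p_b'.$$
For $\beta=\infty$, we have $y\ge0$ whenever $p_a>0$. Multiply by $|A_{ba}|^2$ and sum. ∎

In (CJ) we use instead the standard insertion identity, which is immediate from the definitions. For $\beta<\infty$ and $G(x,X)\ge0$ symmetric in the configuration $X$,
$$\Big\langle\sum_iG(x_i,X\setminus x_i)\Big\rangle_{N+1}=\int_\Lambda\Big\langle G(x,X)\,e^{-\beta(\phi(x)-\mu(N+1))}\Big\rangle_N\,dx. \tag{12}$$

## 4. Inserting and removing a particle

**Lemma 5 (insertion).** *Let $F$ be a positive Lipschitz function of $\Phi$, and let primes refer to $N+1_\alpha$. Put $\omega=1$ in the quantum models and $\omega=n$ in (CJ). Then*
$$\mu_\alpha(N+1_\alpha)\langle F^2\rangle\le\big\langle F^2\big(e_\alpha\phi_\eta(0)+C+Cn^{2/3}\big)\big\rangle+\langle\Gamma(F)\rangle+C\langle\omega F^2\rangle' .$$

*Proof.* In the quantum models we insert the particle into an empty ball, which eliminates all exchange terms. Fix $z\in B_1$. For a configuration $X$, set
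$$d_z=\min\{1,\min_j|x_j-z|\},\qquad u(x;X)=(2/d_z)^{3/2}\chi\big(2(x-z)/d_z\big).$$
Then $\int u^2dx=1$ and $\int u\nabla_ju\,dx=0$. Moreover $\int\Gamma(u)\,dx\le Cd_z^{-2}$, where $\Gamma$ now includes the derivative in $x$. If $\Psi\in H^1$, Hardy's inequality gives $\Psi/d_z\in L^2$. Cutting off near $d_z=0$ then shows that $u\Psi\in H^1$.

Give the new particle a fixed spin state. Let $J\Psi$ be $(N_\alpha+1)^{-1/2}$ times the sum of the $N_\alpha+1$ terms that symmetrize or antisymmetrize $u\Psi$. In each term the inserted particle is the unique particle nearest to $z$. The terms, and their gradients, therefore have disjoint supports up to null sets. Hence $J$ is an isometry, and $J\Psi$ has the same energy as $u\Psi$.

In the empty ball of radius $d_z$ about $z$, the Laplacian of $\phi$ is a bounded constant. The mean value property gives $\int u^2\phi\,dx=\phi(z)+O(1)$. The kinetic cross terms vanish because $\int u\nabla_ju\,dx=0$. Thus
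$$(J\Psi,H'J\Psi)\le(\Psi,H\Psi)+\big(\Psi,(e_\alpha\phi(z)+Cd_z^{-2})\Psi\big).$$
Take $A=JF$. By (10),
$$\mathcal E(A)\le\langle\Gamma(F)\rangle+\langle F^2(e_\alpha\phi(z)+Cd_z^{-2})\rangle .$$
We have $A^*A=F^2$. Since $\theta=0$ on $B_2$, insertion does not change $\Phi$. Hence $JF=FJ$ and $AA^*=FJJ^*F\le F^2$.

Apply Lemma 4 with $t=0$, and integrate against $\eta(z)\,dz$. For $0<r\le1$,
$$\int_{B_1}d_z^{-2}dz\le C(r^{-2}+nr).$$
The choice $r=(1+n)^{-1/3}$ finishes the quantum case.

In (CJ), use (12) with $G=\eta(x)F^2$ and the inequality $-y\le\beta^{-1}e^{-\beta y}$. At $\beta=\infty$, minimality gives $\phi(x)\ge\mu(N+1)$ directly. ∎

**Lemma 6 (removal).** *Let particle $1$ have species $\alpha$, and let primes refer to $N-1_\alpha$. Let $\phi'$ be the potential of the remaining particles. Let $F$ be a positive Lipschitz function of their positions, symmetric within each species. Then*
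$$N_\alpha\big\langle\eta(x_1)F^2\big(e_\alpha\phi'(x_1)-\mu_\alpha(N)\big)\big\rangle\le N_\alpha\big\langle\Gamma(\chi(x_1)F)\big\rangle+C\langle(1+n)F^2\rangle' .$$

*Proof.* For $q\in\mathbb R^3$ and a spin state $\sigma$, let $a_{q\sigma}$ annihilate a particle of species $\alpha$ in the orbital $\chi(x)e^{iq\cdot x}\otimes\sigma$. Put $A=Fa_{q\sigma}$. For either statistics, $AA^*\le(1+n)F^2$.

Apply Lemma 4 with $t=|q|^2/2m_\alpha$, sum over $\sigma$, and integrate against $dq/(2\pi)^3$. The last term in that lemma contributes at most $C\langle(1+n)F^2\rangle'$. By Plancherel's theorem in $x_1$, the term $\langle A^*A\rangle$ integrates to $N_\alpha\langle\eta(x_1)F^2\rangle$. Likewise $\mathcal E(A)+t\langle A^*A\rangle$ integrates to
$$N_\alpha\sum_ap_a\Big(f\psi_a,\Big(H'-\frac{\Delta_1}{2m_\alpha}-E_a\Big)f\psi_a\Big),\qquad f=\chi(x_1)F.$$
Now use $H'-\Delta_1/2m_\alpha=H-e_\alpha\phi'(x_1)$, identity (10), and $\mathcal F'-\mathcal F=-\mu_\alpha(N)$.

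In (CJ), identity (12) gives
$$N\big\langle\eta(x_1)F^2e^{\beta(\phi'(x_1)-\mu(N))}\big\rangle=\langle F^2\rangle',$$
and we use $y\le\beta^{-1}e^{\beta y}$. At $\beta=\infty$, minimality gives $\phi'(x_1)\le\mu(N)$. ∎

**Lemma 7.** *For every species, $|\mu_\alpha(N)|\le C$.*

*Proof.* Apply Lemma 5 to $N-1_\alpha$ with $F=1$. Since $\langle\phi_\eta(0)\rangle=0$, we get $\mu_\alpha(N)\le C$.

Next apply Lemma 6 with $F=1$. Its right side is bounded. On the left, translation invariance replaces $\eta(x_1)$ by $1/V$. Summing over species gives
$$\sum_\alpha N_\alpha\mu_\alpha(N)\ge2\langle U\rangle-CV\ge-CV.$$
The upper bounds just proved and (1) now give a lower bound for each $\mu_\alpha(N)$. ∎

## 5. Proof of Theorem 1

Let $M(N)=\langle\phi(0)^2\rangle_N$, and let $M_*(N)$ be the largest of the numbers $M(N\pm1_\alpha)$. Since $\int g^2\le CL$, the triangle inequality gives the crude bound
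$$M(N)\le CL^4. \tag{13}$$
Put
$$\mathcal R=1+M(N)^{1/2}+M_*(N)^{1/2}.$$
Steps 1 and 2 will show that
$$M(N)\le C\mathcal R. \tag{14}$$

### Step 1. The sign of the potential that attracts a particle

Apply Lemma 5 with $F=(1+(e_\alpha\Phi)_-)^{1/2}$. Then $\Gamma(F)\le C\Gamma(\Phi)$ and
$$F^2e_\alpha\Phi=e_\alpha\Phi-(e_\alpha\Phi)_-^2 .$$
Using Lemma 7, we obtain
$$\langle(e_\alpha\Phi)_-^2\rangle\le C\big\langle(1+|\Phi|)\big(1+n^{2/3}+|\phi_\eta(0)-\Phi|\big)\big\rangle+C\langle\Gamma(\Phi)\rangle+C\langle\omega(1+|\Phi|)\rangle' .$$
By Cauchy–Schwarz, (11) and Lemma 3(iii), the right side is at most $C\mathcal R$. Using (11) once more,
$$\langle(e_\alpha\phi(0))_-^2\rangle\le C\mathcal R. \tag{15}$$
In (QM) charges of both signs occur, so (14) follows. In jellium, (15) controls only $\phi_-$.

### Step 2. The positive part in jellium

Removal will control the potential near particles. Poisson's equation will then transfer this control to a typical point.

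Write $\bar\rho=N/V$ and $\rho_\xi=\xi*\sum_j\delta_{x_j}$, with the configuration extended periodically. Fields written without an argument are evaluated at $0$. We need two facts about radial, exponentially decaying probability densities $\xi$.

First, $y\mapsto\phi(y)-\frac{2\pi}3\bar\rho\,|y-x|^2$ is superharmonic on $\mathbb R^3$. As in the isotropic averaging method [24], this gives
$$\phi_\xi(x)\le\phi(x)+C_\xi. \tag{16}$$

Second, $-\Delta\phi_\xi=4\pi(\rho_\xi-\bar\rho)$. For nondecreasing $G\in C^1$ and the smooth kernels $\xi$ used below, integration by parts gives
$$\int_\Lambda(\rho_\xi-\bar\rho)\,G(\phi_\xi)=\frac1{4\pi}\int_\Lambda G'(\phi_\xi)|\nabla\phi_\xi|^2\ge0 .$$
Take $G(t)=t_+^2$ and $G(t)=-t_-^2$. By translation invariance,
$$\bar\rho\,\langle(\phi_\xi)_+^2\rangle\le\langle\rho_\xi(\phi_\xi)_+^2\rangle,\qquad \langle\rho_\xi(\phi_\xi)_-^2\rangle\le\bar\rho\,\langle(\phi_\xi)_-^2\rangle. \tag{17}$$

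Let $\zeta(x)=e^{-|x|}/8\pi$. A shift of length at most $1$ changes $\zeta$ by a factor of at most $3$. Define
$$h=1+(\zeta*|\phi|)(0),\qquad \ell=(\zeta*\phi_-)(0).$$
Let $h',\ell'$ be the same quantities with particle $1$ omitted. They differ from $h,\ell$ by at most $\sup(\zeta*|g|)\le C$. We apply Lemma 6 with $F=\sqrt{h'}$.

*The gain.* For $x_1\in B_1$, (16) gives
$$\phi'(x_1)\ge(\zeta*|\phi'|)(x_1)-2(\zeta*\phi'_-)(x_1)-C\ge\tfrac13h'-6\ell'-C .$$
By Lemma 7 and Young's inequality,
$$F^2\big(\phi'(x_1)-\mu(N)\big)\ge ch^2-C(1+\ell^2).$$

*The cost.* Put $b=(\zeta*|\nabla g|)^2$. Then $|\nabla_jh'|^2\le b(x_j)$. Since $h'\ge1$,
$$\Gamma(\chi(x_1)F)\le C\,\mathbf 1_{B_1}(x_1)\,\big(h+Q(b)\big).$$
The function $|\nabla g|\le C|x|^{-2}$ is the sum of a function with bounded $L^1$ norm and one with bounded $L^2$ norm. Young's convolution inequality gives $\int_\Lambda b\le C$. Also $b\le9\,\eta*b$, so $Q(b)\le9\int_\Lambda b(y)\rho_\eta(y)\,dy$. Minkowski's inequality and Lemma 3 give $\|Q(b)\|\le C$. Similarly, $\|h\|\le1+M(N)^{1/2}$, and the corresponding bound holds in the primed system.

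Insert these estimates in Lemma 6. Using permutation symmetry, Cauchy–Schwarz and $\|n\|\le C$, we get
$$\langle\rho_\eta h^2\rangle\le C\langle\rho_\eta\ell^2\rangle+C\mathcal R. \tag{18}$$

To bound the remaining term, take $\xi=\zeta*\eta$. Then
$$\langle\rho_\eta\ell^2\rangle\le\langle\rho_\xi\,\phi_-^2\rangle\le C+2\langle\rho_\xi(\phi_\xi)_-^2\rangle\le C+2\bar\rho\,\langle(\phi_\xi)_-^2\rangle\le C+2\bar\rho\,\langle\phi_-^2\rangle .$$
The first and last inequalities use Jensen's inequality and translation invariance. The second is (16), and the third is (17). By (15), the result is at most $C\mathcal R$.

Finally, $\eta\le C\zeta$, so $|\phi_\eta|\le Ch$. By (17) and (18),
$$\bar\rho\,\langle(\phi_\eta)_+^2\rangle\le C\langle\rho_\eta h^2\rangle\le C\mathcal R .$$
Together with (11) and (15), this proves (14) in jellium.

### Step 3. Closing the estimate

By Young's inequality, (14) implies
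$$M(N)\le C+\tfrac12M_*(N).$$
We may take this to hold throughout the larger density range $[\rho_0/2,2\rho_1]$. Starting from particle numbers satisfying (1), we can iterate it $r=\lfloor\rho_0V/2\rfloor$ times without leaving that range. With (13), this yields
$$M(N)\le2C+2^{-r}CL^4,$$
which is bounded uniformly in $L$. The identity in (2) is (4) with $f=g$, so (2) is proved.

Let $\nu$ be the measure with mass $16\pi^2S(k)/(V|k|^4)$ at each $k\ne0$. Its total mass is $M(N)$. We have
$$\hat{\mathbf 1}_{B_R}(k)=\frac{4\pi R}{|k|^2}\,\Theta(R|k|),\qquad\Theta(t)=\frac{\sin t}t-\cos t .$$
Therefore
$$\operatorname{Var}Q(B_R)=R^2\int\Theta(R|k|)^2\,d\nu(k). \tag{19}$$
Since $|\Theta|\le2$, (3) follows. ∎

## 6. Proof of Theorem 2

### Part (a)

This is a lower bound of Beck's type [2]. The doubling argument is borrowed from lattice point counting [22].

For small $\varepsilon$ we have $\langle Q(B_\varepsilon)^2\rangle\ge c\varepsilon^3$. In jellium this follows from $Q(B_\varepsilon)^2\ge Q(B_\varepsilon)$.

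In (QM), (8) gives $\langle\sum_i\delta_i^{-1}\rangle\le CV$. So for small $\varepsilon$, at least half of the electrons, in expectation, have $\delta_i>2\varepsilon$. If $B_\varepsilon$ contains $r\ge1$ such electrons, it contains no nucleus, and $Q(B_\varepsilon)^2\ge r$. The claim follows by translation invariance.

Now $\langle Q(B_\varepsilon)\rangle^2\le C\varepsilon^6$ and $|\Theta(t)|\le t^2/3$. By (19) and (2),
$$c\varepsilon^3-C\varepsilon^6\le\operatorname{Var}Q(B_\varepsilon)\le4\varepsilon^2\,\nu(|k|>1)+C\varepsilon^6 .$$
Fixing a small $\varepsilon$ gives $\nu(|k|>1)\ge c$.

Since $\cos2t=2\cos^2t-1$, we have $\max(|\cos t|,|\cos2t|)\ge1/2$. Hence $\max(|\Theta(t)|,|\Theta(2t)|)\ge1/4$ for $t\ge4$. Part (a) follows from (19).

### Part (b)

We use the two-sided deformation to obtain structure factor bounds of the kind found by Mermin [19] and by Mihara and Puff [20]. Fix $K\ge1$. We claim that for $0<|k|\le K$,
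$$S(k)\ge c_K|k|^2\ \text{ in (QJ)},\qquad S(k)\ge c_K|k|^2/\beta\ \text{ in (CJ)}. \tag{20}$$
Put $A=\sum_j\cos(k\cdot x_j)$, so that $\langle A^2\rangle=VS(k)/2$. Let $\tau_s$ be the flow of $v(x)=-k\sin(k\cdot x)$, and set
$$U''=\frac{d^2}{ds^2}U(\tau_sx_1,\dots,\tau_sx_N)\Big|_{s=0}.$$

*The potential energy defect.* For fixed $L$ and $k$, the first two $s$-derivatives of each pair term are $O(|x_i-x_j|^{-1})$, locally uniformly in $s$. We may therefore differentiate under the expectation. Averaging over common translations gives
$$\langle U''\rangle=\Big\langle\sum_{i<j}G(x_i-x_j)\Big\rangle,\qquad G(x)=(1-\cos k\cdot x)(k\cdot\nabla)^2g(x).$$
Split $G=G_Y+G_w$ according to $g=Y+w-4\pi/V$. By (5), any even kernel $f$ with $|\hat f(q)|\le(1+|q|^2)^{-2}$ satisfies
$$\Big|\Big\langle\sum_{i<j}f(x_i-x_j)\Big\rangle\Big|\le CV. \tag{21}$$

We have $|G_Y|\le C|k|^4\tilde Y$, where $\tilde Y$ is the periodization of $e^{-|x|/2}/|x|$. The expected pair sum of $\tilde Y$ is at most $CV$, by Lemma 3(i) and by (21) applied to a multiple of $\tilde Y-Y$.

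Next let $\lambda(q)=(k\cdot q)^2\hat w(q)$. Then
$$\hat G_w(q)=\tfrac12\lambda(q+k)+\tfrac12\lambda(q-k)-\lambda(q).$$
This is $O(|k|^2)$ for all $q$, and $O(|k|^4|q|^{-4})$ for $|q|\ge2K$ by Taylor's formula. So (21) applies again, and
$$\langle U''\rangle\le C_K|k|^2V. \tag{22}$$

*The classical case.* Let $\mathcal X=\sum_jv(x_j)\cdot\nabla_j$ and $\Omega=\beta\mathcal XU-\sum_j\operatorname{div}v(x_j)$. The weight $e^{-\beta U}$ vanishes to infinite order at collisions. Integration by parts gives
$$\langle A\Omega\rangle=\langle\mathcal XA\rangle=\tfrac12N|k|^2,\qquad\langle\Omega^2\rangle=\langle\mathcal X\Omega\rangle=\beta\langle U''\rangle+\tfrac12N|k|^4 .$$
Cauchy–Schwarz and (22) yield (20).

*The quantum case.* Define the unitary operators
$$(W_s\psi)(x_1,\dots,x_N)=\prod_j\big(\det D\tau_s(x_j)\big)^{1/2}\,\psi(\tau_sx_1,\dots,\tau_sx_N).$$
Their generator is $\sum_j\big(v(x_j)\cdot\nabla_j+\frac12\operatorname{div}v(x_j)\big)=-m[H,A]$, where $m$ is the mass.

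After a change of variables, the kinetic energy of $W_s\psi$ is
$$\frac1{2m}\sum_j\int\big|P_s(x_j)\nabla_j\psi+\gamma_s(x_j)\psi\big|^2,$$
where $P_s=(D\tau_s)^{\mathsf T}\circ\tau_{-s}$ and $\gamma_s=\frac12(\nabla\log\det D\tau_s)\circ\tau_{-s}$. For $r\le2$, the $r$-th $s$-derivatives of $P_s$ and $\gamma_s$ at $0$ are $O(|k|^{2r})$ and $O(|k|^{2r+1})$ respectively. The second derivative of the mean kinetic energy is therefore at most $C|k|^4(\langle T\rangle+|k|^2N)$. With (22), this bounds the two-sided defect:
$$\lim_{s\to0}\frac{\mathcal E(W_s)+\mathcal E(W_{-s})}{s^2}\le C_K|k|^2V. \tag{23}$$
Here $\mathcal E$ is taken with $H'=H$. On the other hand,
$$\mathcal E(W_s)+\mathcal E(W_{-s})=\sum_{a,b}(p_a-p_b)(E_b-E_a)\,|(W_s)_{ba}|^2,$$
and every term is nonnegative. For $a\neq b$, we have $(W_s)_{ba}/s\to-m(E_b-E_a)A_{ba}$.

Set
$$I_r=\sum_{a,b}|p_a-p_b|\,|E_b-E_a|^r\,|A_{ba}|^2 .$$
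Fatou's lemma and (23) give $I_3\le C_K|k|^2V$. Identity (10) gives $I_1=2\langle\Gamma(A)\rangle=N|k|^2/2m$. Also $I_0\le2\langle A^2\rangle=VS(k)$. Hölder's inequality $I_1^3\le I_0^2I_3$ now yields (20).

*Conclusion.* Let $f=\eta*\mathbf 1_{B_R}$. It falls from $1$ to $0$ across a shell of width $2$, so $\int|\nabla f|^2\ge cR^2$. By the formula for $\hat{\mathbf 1}_{B_R}$ and Parseval's identity for $\eta$,
$$\frac1V\sum_{|k|>K}|k|^2|\hat f(k)|^2\le\frac{CR^2}{K^2}.$$
Choose $K$ large, independently of $R$ and $L$. Then $V^{-1}\sum_{|k|\le K}|k|^2|\hat f(k)|^2\ge cR^2$. Since $|\hat f|\le|\hat{\mathbf 1}_{B_R}|$, part (b) follows from (4) and (20). ∎

**Remark.** By (2) and (4), $\operatorname{Var}Q(f)\le C\sup_{k\ne0}|k|^4|\hat f(k)|^2$ for every $f\in L^2(\Lambda)$. So (3) also holds for dilates of any smooth convex body with positive Gaussian curvature, since the Fourier transform of its indicator is $O(|k|^{-2})$. Potential fluctuations such as (2) were previously studied under clustering assumptions by Lebowitz and Martin [21]. The finer large deviation laws predicted in [12] are not addressed here.
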